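# Disjoint Lagrangian spheres in Fano hypersurfaces via self-embeddings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth projective hypersurface of large degree and large odd dimension contains infinitely many pairwise disjoint Lagrangian spheres. The lower bound on the degree is independent of the dimension, so the result covers Fano hypersurfaces of arbitrarily large index. Thus Varchenko's bound on the number of nodes has no symplectic counterpart, even for Fano hypersurfaces. The spheres come from a Weinstein domain which embeds into the complement of one of its own exact Lagrangians. As an application, Seidel's finiteness theorem for dilations does not extend to cyclic dilations, which answers a question of Y. Li.

## 1 Introduction and overview of the results

### 1.1 Disjoint Lagrangian spheres

Let $X\subset\mathbb CP^{n+1}$ be a smooth hypersurface of degree $d$ with the Fubini–Study form. A nodal degeneration of $X$ produces pairwise disjoint Lagrangian spheres in $X$, one for each node. Varchenko [Var83] bounded the number of nodes by Hodge theory, and Seidel [Sei14, Section 1a] asked how such bounds compare with arbitrary collections of disjoint Lagrangian spheres. The most basic form of his question is the following.

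**Question 1.1.1.** *Is the number of pairwise disjoint Lagrangian spheres in $X$ bounded in terms of $n$ and $d$? Is this true at least when $X$ is Fano?*

For even $n$ the intersection form gives a bound. For odd $n$, the known bounds need strong Floer-theoretic hypotheses. Entov–Polterovich [EP09] bound the number of disjoint monotone Lagrangians with non-zero Floer cohomology when quantum cohomology is semi-simple. Seidel [Sei14, Theorem 1.4] bounds the number of disjoint spheres in a Liouville manifold with a dilation.

In the other direction, Keating–Smith–Wemyss [KSW26, Proposition 6.11] found a closed symplectic six-manifold with infinitely many disjoint Lagrangian spheres. Their spheres are separated by an irrational flux, which an integral symplectic form does not provide.

### 1.2 Main result for hypersurfaces

**Theorem A.** *There are integers $d_0,n_0$ such that every smooth hypersurface in $\mathbb CP^{n+1}$ of degree $d\ge d_0$ and odd dimension $n\ge n_0$ contains infinitely many pairwise disjoint Lagrangian submanifolds diffeomorphic to $S^n$.*

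Since $d_0$ is independent of $n$, both parts of Question 1.1.1 have a negative answer.

**Remark 1.2.1.**

1. For $n\ge 2d$ the minimal Maslov number $2(n+2-d)$ exceeds $n+1$, so all these spheres have non-zero Floer cohomology. Hence semi-simplicity cannot be dropped from the Entov–Polterovich bound.
2. Our constants are large. The method says nothing about threefolds or small degrees.

### 1.3 Legendrian spheres without short chords

Theorem A is deduced from a statement about the unit sphere $S^{2n+1}\subset\mathbb C^{n+1}$. We use the contact form $\alpha=\sum(x_jdy_j-y_jdx_j)$, whose Reeb flow is multiplication by $e^{i\theta}$.

**Theorem B.** *For every sufficiently large odd $n$ there is $\theta_0>0$ with the following property. For every sufficiently large $d$ there are Legendrian spheres $\Lambda_1,\Lambda_2,\ldots\subset S^{2n+1}$ and a homogeneous polynomial $f$ of degree $d$ with an isolated critical point such that:*

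1. *Each $\Lambda_k$ bounds an embedded Lagrangian disc in the ball, conical near the boundary.*
2. *If $|\theta|<\theta_0$ and $e^{i\theta}\Lambda_k$ meets $\Lambda_l$, then $\theta=0$ and $k=l$.*
3. *$\operatorname{Re}f$ has a positive lower bound on $\bigcup_k\Lambda_k$.*

A Thom–Sebastiani sum of many such polynomials has large dimension and the same degree. Products of the discs then give Theorem A.

**Remark 1.3.1.** The proof of Theorem B has three parts.

1. Section 3 constructs a Weinstein domain which embeds into the complement of an exact $T^3\times S^r$ in itself. We use a cube complex of the affine type studied by Skipper–Steinberg [SS20] and Caprace–Vast [CV26].
2. Section 4 obtains spheres from $T^3\times S^r$ by repeated cutting and pasting. As in [KSW26], Lagrangians wind around a loop whose monodromy displaces their cross-section. Our monodromy is a self-embedding, as in Huang's partial mapping tori [Hua20].
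3. Section 5 builds $f$ from peak polynomials, in the spirit of [BPU95, DS95, AGM01].

### 1.4 Application

Li [Li24] and Zhou [Zho22] generalized dilations to cyclic dilations and $k$-dilations. A Liouville domain has a $k$-dilation for some $k$ exactly when its first Gutt–Hutchings capacity $c_1^{GH}$ is finite, and it then has a cyclic dilation [Zho22, Section 1.1]. Li suggested a positive answer to the following question.

**Question 1.4.1** ([Li24, Section 5.4]). *Does $c_1^{GH}<\infty$ imply a bound on the number of pairwise disjoint Lagrangian spheres?*

**Theorem C.** *Let $d\ge d_0$ and let $n\ge\max(n_0,d)$ be odd. The Milnor fibre of $z_0^d+\dots+z_n^d$ has finite $c_1^{GH}$ and contains infinitely many pairwise disjoint Lagrangian spheres.*

## 2 Preliminaries

### 2.1 Cores

Let $(W,\lambda)$ be an exact symplectic manifold with Liouville field $Z$. A compact invariant set $K$ is a *core* if the backward flow is complete and eventually carries each compact set into any given neighbourhood of $K$.

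In this case there is a smooth proper function $\rho\ge0$ which vanishes on $K$ and satisfies $Z\rho>0$ elsewhere [Wil69]. Its sublevel sets are Liouville domains. The same argument with a parameter shows that a family with uniformly attracting cores gives a Liouville homotopy. Homotopic domains have exact symplectomorphic completions [CE12, Proposition 11.8].

We call $W$ *Weinstein* if these domains are Liouville homotopic to a Weinstein domain. We pass freely between $W$, its completion $\widehat W$, and backward invariant neighbourhoods of $K$.

**Lemma 2.1.1.** *Let $j:K\to Q$ be a locally injective continuous map from a compact metric space to a manifold. Then $j$ extends to a local diffeomorphism from a manifold $U\supset K$. The germ of $U$ along $K$ is unique.*

*Proof.* By compactness there are $r_1,r_2>0$ such that $d(a,b)\le2r_1$ and $d(ja,jb)<2r_2$ imply $d(a,b)<r_1/2$. On $\{(a,z):d(ja,z)<r_2\}$, identify $(a,z)$ with $(b,z)$ when $d(a,b)<r_1$. This is an equivalence relation, open and closed among pairs over the same $z$. The quotient is $U$. Two such extensions are identified near $K$ by their local inverses. ∎

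### 2.2 Blocks

Manifolds with corners are assumed to have embedded faces. A *block* is an exact symplectic manifold with corners which has a core, and whose faces have collars
$$(F\times T^*[0,1),\ \lambda_F+p\,ds)$$
compatible at the corners. We also call the block $F$ a face. Blocks are a version of Liouville sectors [GPS20].

The *convexification* $W^c$ is obtained by extending the collars to $s\in(-\infty,1)$ and subtracting $d(p\,y(s))$ from $\lambda$. Here $y\le0$ is $C^1$-small, zero for $s\ge1/2$, and a negative constant for $s\le0$. This adds the outward component $y\,\partial_s$ to $Z$.

A block is *Weinstein* if its convexification and those of all its faces and corners are Weinstein. Cotangent bundles of compact manifolds with corners are examples, and the property is preserved by products.

**Lemma 2.2.1.** *Suppose a block $W$ contains $(F\times T^*(-1,1),\lambda_F+p\,dt)$, compatibly with the collars. Let $W_0$ be obtained by cutting along $t=0$. If $W_0^c$ and $F^c$ are Weinstein, so is $W^c$. Its handles are those of $W_0^c$, together with one $(i+1)$-handle for each $i$-handle of $F^c$.*

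*Proof.* Subtract $d(p\,y(t))$, where $y\,\partial_t$ is small and points towards $t=0$. This exhibits $W^c$ as $W_0^c$ with a Liouville handle attached along two copies of $F^c$. When $F^c$ is Weinstein, this handle is a Weinstein cobordism with the stated handles [Avd21, Eli18]. ∎

**Definition 2.2.2.** A compact stably framed manifold with corners $M$ is *wandering* if the following data exist: a Weinstein block $W$ with core $K$, an exact Lagrangian embedding $M\subset W$, an embedding $\iota$ of a neighbourhood of $K$ into $W$, and a stable complex trivialization $\mathfrak t$ of $TW$. We require:

1. $\iota^*\lambda=a\lambda+d\varphi$ for a constant $a>0$, and $\iota(K)\cap M=\emptyset$.
2. $\mathfrak t$ extends the complexified framing of $M$, and $\iota^*\mathfrak t$ is homotopic to $\mathfrak t$.
3. The faces of $M$ correspond to those of $W$. In each collar, $M$ is $Y\times[0,1)$ for some $Y\subset F$, the map is $(x,s,p)\mapsto(\iota x,s,ap)$, and $\varphi$ depends only on $x$.

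After precomposing with the backward flow and shrinking $W$, we may assume that $a<1$ and that $\iota$ maps the closure of $W$ into $W\setminus M$.

### 2.3 Flexibility

We use two standard consequences of the $h$-principle.

**(F1)** A subcritical Weinstein domain of dimension at least six with a complex trivialization of its tangent bundle is a Weinstein subdomain of a domain homotopic to the standard ball. The trivialization extends.

To see this, embed the domain smoothly in $\mathbb C^n$ with the given trivialization, using Smale–Hirsch theory and general position. Its Morse function extends without critical points of index above $n$ [CE15, Lemma 2.1]. Existence and uniqueness of flexible Weinstein structures [CE12, Theorems 13.1 and 14.5] give the claim.

**(F2)** Let $W\subset W'$ be a Weinstein subdomain of dimension $2n$, with cores $K\subset K'$. Let $j$ be a contact embedding of a neighbourhood of $K\times0$ in $(W\times\mathbb R,dz+\lambda)$ into $\mathbb R^{2n+1}$. If the induced trivialization of $TW$ extends over $W'$, then the germ of $j$ extends to a contact embedding near $K'\times0$.

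Here one extends over one core disc at a time by Gromov's $h$-principle for isotropic immersions with prescribed normal data [EM02]. General position makes the extension injective on $K'$, and the isotropic neighbourhood theorem thickens it.

## 3 Proof of Theorem B – Part 1

In this section we prove the following.

**Proposition 3.0.1.** *For some $r$, the manifold $C=T^3\times S^r$ with its product framing is wandering.*

### 3.1 A cube complex

Let $\mathbb K=\mathbb F_7(u)$, and label the points of $S=\mathbb F_7^\times$ as $a_1,b_1,a_2,b_2,a_3,b_3$. Let $R$ consist of the rational functions which vanish at $\infty$ and have poles only in $S$. Put $\mathbb A=\prod_{v\in S}\mathbb K_v$. Partial fractions give $\mathbb A=R\oplus\prod_v\mathcal O_v$.

For $x\in\mathbb R^3$ set
$$\mathbb A_x=\{z\in\mathbb A:\operatorname{ord}_{a_i}z\ge x_i,\ \operatorname{ord}_{b_i}z\ge-x_i\text{ for }i=1,2,3\}.$$
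The space $\widetilde B$ of pairs $(x,z\bmod\mathbb A_x)$ is a product of three graphs. In each of them, every vertex has seven edges going up and seven going down.

Put $X_i=(u-a_i)/(u-b_i)$. The group $\Gamma=R\rtimes\mathbb Z^3$ acts by
$$(h,w)\cdot(x,z)=(x+w,X^wz+h).$$
The action is free, and transitive on vertices. So $B=\widetilde B/\Gamma$ is a finite cube complex with one vertex $o$ and a projection to $T^3=\mathbb R^3/\mathbb Z^3$. A *sheet* is a local section of this projection. A function on $B$ is *basic* if it is locally pulled back from a smooth function on $T^3$. Basic partitions of unity exist.

Choose a diffeomorphism $\tau$ of $\mathbb R$ which is the identity near $0$ and satisfies $\tau(x+1)=\tau(x)+7$. Apply it in each coordinate and define
$$\tilde\sigma(x,z)=(\tau x,z^7+c),\qquad c=u^6-1.$$
This map is injective. It is equivariant for the endomorphism
$$\phi(h,w)=(h^7+(1-X^w)^7c,\ 7w)$$
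of $\Gamma$, so it induces a locally injective map $\sigma:B\to B$. Since $z^7+c\equiv z$ modulo the maximal ideal of each $\mathcal O_v$, the map $\sigma$ is the identity near $o$.

Extend $\sigma$ to $B^+=B\sqcup T^3$ by the section $x\mapsto[x,0]$. The set
$$\Omega=\{(b,b')\in B^+\times B^+:b\ne b',\ \sigma b=\sigma b'\}$$
is a finite cell complex. It maps to $T^3$ through $\sigma b$.

**Lemma 3.1.1.** *The map $\Omega\to T^3$ lifts to $\mathbb R^3$.*

*Proof.* It suffices to show that the lifted coordinate $x$ is bounded on the universal cover of each component.

For a component in $B\times B$, this cover maps into $\{(p,p'):\gamma\tilde\sigma p=\tilde\sigma p'\}$ for a fixed $\gamma=(h,w)\notin\phi(\Gamma)$. Multiplying $\gamma$ by an element of $\phi(\Gamma)$, we may assume that $w=0$ or $w\notin7\mathbb Z^3$. Put $h_0=(X^w-1)c+h$. At a point of this set we have
$$h_0+X^wz^7-z'^7\in\mathbb A_x.$$
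If $x$ is unbounded, then $h_0$ lies in the closed subspace $\mathbb K_v^7+X^w\mathbb K_v^7$ for some $v\in S$. The elements $1,u,\dots,u^6$ are a basis both of $\mathbb K$ over $\mathbb K^7$ and of $\mathbb K_v$ over $\mathbb K_v^7$. Hence $h_0\in\mathbb K^7+X^w\mathbb K^7$.

If $w=0$, this gives $h\in R^7$ and $\gamma\in\phi(\Gamma)$, a contradiction. Otherwise
$$(X^w-1)(c+z^7)+h\in\mathbb K^7\tag{3.1.1}$$
for some $z\in\mathbb K$. The form $dX^w/X^w$ is non-zero with at most six simple poles, so it has at most four zeros. Thus $1\le\operatorname{ord}_\infty(X^w-1)\le5$. Also $\operatorname{ord}_\infty(c+z^7)$ is either $-6$ or a negative multiple of $7$. So the order of (3.1.1) at $\infty$ is negative and prime to $7$, again a contradiction.

For a component involving $T^3$, the same argument gives $h-c\in\mathbb K^7$. This is impossible because its order at $\infty$ is $-6$. ∎

### 3.2 Distances between sheets

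Let $B_i$ be the part of $B$ over $\{x_i=0\}$. The part over $\{0<\pm x_i<1/4\}$ is $B_i^\pm\times(0,1/4)$, where $B_i^\pm\to B_i$ is a sevenfold covering.

By normalizing a fine partition of unity, choose basic maps $\nu_i^\pm$ from $B_i^\pm$ to six mutually orthogonal Euclidean spaces. We require them to send each fibre of the covering to orthogonal vectors of length $1/\sqrt2$, and to be locally constant over a neighbourhood of $o$.

Let $m$ be a large integer. Let $\chi$ be supported in $[0,1/4)$, smooth away from $0$, and equal to $s^m$ for small $s\ge0$. Put
$$E^0=\sum_{i,\pm}\chi(\pm x_i)\,\nu_i^\pm.$$
Two nearby points $b,b'$ over the same $x$ satisfy
$$|E^0(b)-E^0(b')|^2=A_I:=\sum_{i\in I}|x_i|^{2m},\tag{3.2.1}$$
where $I$ is the set of directions in which they lie on different edges.

Put $\xi=x_1+x_2+x_3$. The covector $dA_I$ is a positive multiple of $d\xi$ only when $I=\{1,2,3\}$ and $x$ lies on the diagonal of the positive octant at $o$. We now modify $E^0$ in that octant. The sheets over it are indexed by $s\in\mathbb F_7^3$. Call $s,t$ *opposite* if they differ in every coordinate. Let $\Delta$ be the open triangle $\{x_i>0,\ \xi=1\}$.

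**Lemma 3.2.1.** *For large $m$ there are smooth maps $E_s$ from $\Delta$ to a Euclidean space $\mathbb E$, and smooth functions $\kappa_s$, equal to $E^0_s$ and $0$ outside a compact set, such that $D_{st}=|E_s-E_t|$ has these properties.*

1. *If $s\ne t$ are not opposite, then $D_{st}$ is positive and has no critical points.*
2. *If $s,t$ are opposite, the same holds away from one point $z_{st}$. In suitable coordinates centred there, $D_{st}=|z|^2$ and $\kappa_s-\kappa_t=z_1$.*

*Proof.* *Step 1.* For $p>1$ put $A'_I=(\sum_{i\in I}x_i^{2mp})^{1/p}$. By Schoenberg's theorem [Sch37], a power less than one of a finite Euclidean metric is the metric of a non-degenerate simplex. So the $A'_I$ are the squared distances of a smooth family of such simplices $(E'_s)$.

Choose $\vartheta:\Delta\to[0,\pi/2]$ with compact support and equal to $\pi/2$ near the centre. Put $E=(\cos\vartheta\,E^0,\sin\vartheta\,E')$, so that
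$$D_{st}^2=\cos^2\!\vartheta\,A_I+\sin^2\!\vartheta\,A'_I.$$
If $j\notin I$, differentiate along $\sum_{i\in I}x_i(\partial_i-\partial_j)$. If $I=\{1,2,3\}$, differentiate along $\partial_i-\partial_j$, where $x_i$ is largest and $x_j$ is smallest. The derivatives of $A_I$ and $A'_I$ are positive, except at the centre in the second case. On the support of $d\vartheta$ they are at least a constant times $mA_I$, uniformly in $p$, while the terms involving $d\vartheta$ are $O(A_I)$.

Fix $m$ large. The only critical point is then a non-degenerate minimum at the centre, for opposite pairs.

*Step 2.* As $p\to\infty$, the function $A'_I$ tends uniformly to $\max_{i\in I}x_i^{2m}$. Choose a small disc $\Delta_0$ about the centre, and then a large $p$. We can arrange that all $D_{st}$ take a common value $\ell$ at regular points of $\Delta_0$. We can also arrange that their values on $\Delta_0$ are so close together that any choice of edge lengths among them defines a non-degenerate simplex.

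We may therefore precompose each $D_{st}$ with its own compactly supported diffeomorphism of $\Delta_0$. Choose distinct points $z_{st}$, one for each unordered opposite pair. These diffeomorphisms act transitively on finite collections of oriented coordinate germs. So we can put the minimum of $D_{st}$ at $z_{st}$, and make all other distances equal to the same affine function near $z_{st}$.

*Step 3.* Near $z_{st}$ the vertices other than $E_s,E_t$ now form a regular simplex. The points whose distance to all of them equals its edge length form a circle containing $E_s$ and $E_t$. Sliding $E_t$ along this circle changes only $D_{st}$.

Write $D_{st}=\mathrm{const}+|z|^2$ in Morse coordinates. Lower it to a function of $|z|^2$ with positive derivative which equals $|z|^2$ near $0$. Add a cut-off of $z_1$, supported near $z_{st}$, to $\kappa_s$. ∎

Extend $E_s,\kappa_s$ homogeneously of degree $m$, and cut the modification off outside a small neighbourhood of $o$. This gives $E:B\to\mathbb E$ and $\kappa:B\to\mathbb R$. For a large Euclidean space $\mathbb R^{r+1}\supset\mathbb E$ and a small $\delta>0$, define
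$$\Phi(b,y)=\delta\kappa(b)+\langle E(b),y\rangle,\qquad(b,y)\in K:=B\times S^r.$$

### 3.3 Liouville structures

Consider a function $\Psi$ on $K$ which is $C^{m-1}$ on sheets, and whose differential defines a continuous map $d\Psi:K\to T^*C$. Let $\eta$ be a vector field on $T^3$ with $|D\eta|\le1/4$. We call $(\Psi,\eta)$ *admissible* if:

- **(A1)** $d\Psi$ is locally injective.
- **(A2)** For some basic $\Theta:B\to\mathfrak{so}(r+1)$, the field $\eta^\sharp=\eta+\Theta y$ satisfies $\eta^\sharp(\Psi_1-\Psi_2)=\Psi_1-\Psi_2$ for any two sheets near a common point.

Lemma 2.1.1 then gives an exact symplectic manifold $U_\Psi\supset K$. By (A2), the function $\Psi-\eta^\sharp\Psi$ is locally pulled back from $C$, so it extends near $K$. Put
$$\lambda=\lambda_{\rm can}-d\big(\langle p,\eta^\sharp\rangle+\Psi-\eta^\sharp\Psi\big).$$
In the fibre coordinate $p'=p-d\Psi_1$ centred on any sheet, the Liouville field is $p'\partial_{p'}$ plus the cotangent lift of $\eta^\sharp$.

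Since $\eta^\sharp$ acts on $S^r$ by rotations, its symmetrized derivative has norm at most $1/2$ once the metric on $S^r$ is scaled down. So the backward flow shrinks $|p'|$ exponentially, and $K$ is a core. A path of admissible pairs gives a Liouville homotopy. Finite differentiability is harmless, since the exact term in $\lambda$ can be smoothed.

Take $\eta=m^{-1}\sum_i\eta_0(x_i)\partial_i$. Here $\eta_0(x)=x$ near $0$, and $\eta_0$ has just one other zero on the circle, which is non-degenerate.

**Lemma 3.3.1.** *For large $m$ and small $\delta$, the pair $(\Phi,\eta)$ is admissible and $U_\Phi$ is Weinstein. Moreover, $(\Phi,\eta)$ is joined to $(\Phi\circ\sigma,\tau^*\eta)$ by a path of admissible pairs.*

*Proof.* A failure of (A1) is a critical point of a difference $\delta k+\langle e,y\rangle$ at which the two sheets are distinct. Where $e\ne0$, it gives a critical point of $\delta k\pm|e|$. Outside the modified cone there is none, by (3.2.1).

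Inside the cone, homogeneity forces the critical value to be zero. For small $\delta$ this can only happen near the ray through $z_{st}$. But the critical value of $\delta z_1\pm|z|^2$ is non-zero. On the ray itself, $de=0$ and $dk\ne0$. This proves (A1).

For (A2), choose $\Theta$ near the walls so that $\Theta\nu=\eta\cdot\nu$ for each of the orthogonal systems $\nu=\nu_i^\pm$. Their Gram matrices are constant, so there is a canonical skew-symmetric solution, linear in $\eta$. It vanishes near $o$, where $\Phi$ is homogeneous.

The Liouville field projects to $\eta$, which is gradient-like for a Morse function on $T^3$. Adding a small cut-off multiple of that function to the function $\rho$ of Section 2.1 gives a function which increases along all non-constant trajectories. The zeros are finitely many spheres $\{b\}\times S^r$. They are normally hyperbolic, since the normal eigenvalues are $1$ and the eigenvalues of $D\eta$ and $1-D\eta$. So the structure is Morse–Bott Weinstein, and a perturbation by Morse functions on these spheres makes it Weinstein (cf. [Sta18]).

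To construct the path we use a rotation. Let $J$ map $\mathbb E$ isometrically into its orthogonal complement. Suppose two maps $e,e'$ to $\mathbb E$ agree wherever a cut-off $\beta$ differs from $1$. For $0\le\theta\le\pi/2$, the paths
$$\cos(\theta\beta)e+\sin(\theta\beta)Je',\qquad\cos(\theta\beta)e'+\sin(\theta\beta)Je'$$
have a common endpoint, so they join $e$ to $e'$. All Gram matrices along the way are convex combinations of those of $e$ and $e'$.

The pair $(\Phi\circ\sigma,\tau^*\eta)$ is admissible and equals $(\Phi,\eta)$ near $o$. At any other point of $B$ mapping to $o$, some direction is unbranched, so opposite pairs do not occur. There we scale $\kappa$ to zero and rotate $E$ to $E^0$, using a cut-off which is homogeneous of degree zero.

Away from $o$, the local differences of sheets are now those of $\sum\chi(\pm x_i)\,\nu_i^\pm\circ\sigma$. We pass to this function by linear interpolation. Finally, we deform $\tau^*\eta$ linearly to $\eta$, and rotate $\nu_i^\pm\circ\sigma$ to $\nu_i^\pm$. All these pairs are admissible. ∎

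### 3.4 Proof of Proposition 3.0.1

We separate the points identified by $\sigma$ using vectors whose mutual distances decrease along $\xi$.

By Lemma 3.1.1, $\xi$ has a real-valued lift to $\Omega$. We normalize its minimum on each component to lie in $[0,1)$, which makes it symmetric. For small $\epsilon>0$, choose a smooth $\varrho_\epsilon\ge1$ on $\mathbb R/\mathbb Z$, with integral at most $4$, such that
$$\varrho_\epsilon\ge\epsilon^{-1/m}\quad\text{on }[0,\epsilon^{1/m}].$$
The function $H=\int_0^\xi\varrho_\epsilon$ on $\Omega$ is bounded independently of $\epsilon$.

Take a fine basic partition of unity $\omega=(\omega_i)$ on $B^+$. Define a symmetric matrix $P$ of basic functions on $B$ as follows. If $\Omega$ meets $\operatorname{supp}\omega_i\times\operatorname{supp}\omega_j$, let $P_{ij}$ be a cut-off of the corresponding branch of $H$, equal to it near the common image of the supports. Otherwise let $P_{ij}=0$. In particular, $P_{ij}=0$ when the supports meet.

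For a small $\epsilon_0>0$, independent of $\epsilon$ and $\delta$, put
$$G=\Big((1+\epsilon_0P\circ\sigma)^{1/2}\omega,\ \sqrt{2-|\omega|^2}\ \omega/|\omega|\Big).$$
We place the target of $G$ in $\mathbb R^{r+1}$ orthogonally to $\mathbb E$. We have $|G|^2=2$. At a point of $\Omega$, the two local branches $G_1,G_2$ satisfy
$$|G_1-G_2|^2=4-2\epsilon_0H\tag{3.4.1}$$
on a full neighbourhood in $T^3$. Also $\epsilon G\to0$ in $C^1$.

Consider the map $B^+\times S^r\to U_\Phi$ given by $\sigma$, followed by fibrewise translation by $\epsilon\,d\langle G,y\rangle$.

**Claim 3.4.1.** *If $\delta$ is small, this map is injective for all sufficiently small $\epsilon$.*

Assume the claim. The image of $T^3\times S^r$ is, after smoothing, an exact Lagrangian $C\subset U_\Phi$. On $B\times S^r$, the map extends by the cotangent lift of $\tau$ and the same translation. This is an exact local symplectomorphism from $U_{\Phi\circ\sigma}$ which is injective on $K$. So it embeds a neighbourhood of $K$ into $U_\Phi\setminus C$.

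By Lemma 3.3.1 and the Liouville flow, a neighbourhood of the core of $U_\Phi$ embeds into that neighbourhood, exactly up to a constant factor. The composition is $\iota$. The product framing of $C$ stably trivializes the tangent bundle of every $U_\Psi$, and $\tau$ preserves this framing up to homotopy. This proves Proposition 3.0.1. ∎

*Proof of Claim 3.4.1.* Suppose that two distinct points have the same image, for a sequence $\epsilon\to0$. By compactness and local injectivity, the pairs accumulate on $\Omega$. We obtain a critical point of
$$\delta k+\langle e+\epsilon(G_1-G_2),y\rangle,$$
where $k,e$ are the differences of $\kappa,E$ on two sheets through a common point of $B$.

Put $N=(|e|^2+\epsilon^2|G_1-G_2|^2)^{1/2}$. Eliminating $y$ and using (3.4.1) gives
$$\pm\delta\,dk+q\,d|e|=\mu\,d\xi,\qquad q=\frac{|e|}N,\qquad\mu=\frac{\epsilon^2\epsilon_0\varrho_\epsilon(\xi)}N>0.\tag{3.4.2}$$
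The term $q\,d|e|$ is read as zero where $e=0$. By (3.2.1), the point lies in the positive octant at $o$, on two distinct sheets $s,t$.

Suppose first that $s,t$ are opposite and the point lies over the coordinate disc at $z_{st}$. Treat $q$ as a constant. By homogeneity, (3.4.2) says that $\pm\delta z_1+q|z|^2$ has a critical point with positive value. It has no critical point if $q=0$, and otherwise its critical value is $-\delta^2/4q$. So this case is impossible.

In all other cases, restrict (3.4.2) to $\Delta$. By Lemma 3.2.1, the point lies over the compact support of $k$, where $D_{st}$ and $|dD_{st}|$ are bounded below. Hence $q=O(\delta)$, with constants independent of $\delta$ and $\epsilon$. It follows that $N=O(\epsilon)$ and $|e|=O(\delta\epsilon)$.

Since $|e|=\xi^mD_{st}$, we get $0<\xi\le\epsilon^{1/m}$ for small $\delta$. The left side of (3.4.2) is therefore $O(\delta\epsilon^{1-1/m})$. On the other hand, the choice of $\varrho_\epsilon$ makes $\mu$ at least a fixed positive constant times $\epsilon^{1-1/m}$. For small $\delta$ this is a contradiction. ∎

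## 4 Proof of Theorem B – Part 2

### 4.1 Gluing wandering manifolds

Wandering manifolds are closed under disjoint union, since the backward flow lets us equalize the constants $a$. They are closed under products with any compact stably framed $P$, using $W\times T^*P$. They are also closed under rounding corners, which only changes the base of the collars. The new face is Weinstein by Lemma 2.2.1.

**Proposition 4.1.1.** *Let $M$ be wandering. Let $M'$ be obtained by identifying two disjoint faces of $M$ through a diffeomorphism which preserves the stable framings up to homotopy. Then $M'$ is wandering.*

The diffeomorphism need not be compatible with $W$ or $\iota$. To allow this, we attach a loop to each of the two faces.

**The loop.** Let $(F,Y)$ be a face of $(W,M)$. Choose a cotangent disc neighbourhood $D$ of $Y$ away from the closure of $\iota(F)$. Choose a function $\psi$ on $F$, supported near $\iota(F)\cup D$, such that $\psi\circ\iota=\varphi$ and $\lambda-d\psi$ is canonical on $D$. Here and below, all choices are products in the collars of the remaining faces.

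The loop $\mathcal L(F)$ has three pieces.

1. The *switch* is $F\times V$. Here $V$ is the two-dimensional block whose core is a train track switch, that is, the disc with three stops. Its three ends are called the trunk, the lower leg and the upper leg.
2. The *junction* is the open set
$$\big((\iota(F)\cup D)\times T^*(-1,1)\big)\cup\big(F\times T^*(0,2)\big)\subset F\times T^*\mathbb R$$
with the form $\lambda+p\,dt-d(\beta(t)\psi)-d(p\,y(t))$. Here $\beta=1$ for $t\le1$ and $\beta=0$ near $2$. The function $y\le0$ is small and supported near $0$, with $y(0)<0$. The end $t=2$ is attached to the trunk.
3. The *return* is $F\times T^*[0,1]$ with the form $g(t)\lambda+p\,dt$, where $g>0$ equals $1$ near $0$ and $a$ near $1$. Its first end is attached to the lower leg. Its second end is attached by $\iota$ to the end $\iota(F)\times\{t=-1\}$ of the junction.

The forms match because $\iota^*(\lambda-d\psi)=a\lambda$. Two ends remain free: the upper leg, with face $F$, and the *entry* $D\times\{t=-1\}$.

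The backward flow crosses $t=0$ from the smaller fibre into the larger one, and it is trapping in the fibre and momentum directions. So $\mathcal L(F)$ is a block.

Put $Y_j=\iota^j(Y)$. These Lagrangians are pairwise disjoint. The functions defined by
$$\rho_0=\psi|_Y,\qquad\rho_{j+1}\circ\iota=a\rho_j+\varphi$$
are primitives of $\lambda$ on them. They are uniformly bounded because $a<1$.

The *$j$-th lap* is the Lagrangian cylinder made of three parts: $Y_j\times\{p=0\}$ in the junction, the product of $Y_j$ with the core arc from the trunk to the lower leg, and $\{x\in Y_j,\ p=g'(t)\rho_j(x)\}$ in the return. The laps join up to an embedded half-infinite cylinder which starts at the entry and has a bounded primitive.

*Proof of Proposition 4.1.1.* Attach a loop to each of the two faces of $W$ along its upper leg. Join the two entries by a *layer*, a cotangent neighbourhood of $Y\times[0,1]$, using the gluing diffeomorphism. Choose the two switches so that both upper legs branch off to the same side of the arc through the layer. Call the result $W'$.

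*The Weinstein property.* Cut $W'$ along the upper legs, the lower legs and the entries. The pieces are $W$, the layer, and two copies of $F\times V$ with cylinders attached to the trunk. A small outward field along these cylinders removes them from the core. So the convexifications of the last two pieces are homotopic to $F^c\times D^2$. Lemma 2.2.1 now applies, both to $W'$ and to its faces and corners.

*The embedding.* On $W$ use $\iota$. On a switch use the product of $\iota$ with the time $\log a$ Liouville flow of $V$. On the junction and the return use, respectively,
$$(x,t,p)\mapsto(\iota x,t,ap),\qquad(x,t,p)\mapsto(\iota x,t,ap+g'(t)\varphi(x)).$$
These maps agree on overlaps and send each lap to the next. They multiply the Liouville form by $a$ up to the differential of a function. That function is $\varphi$ on the switch, $\varphi-\beta(\varphi-a\psi)$ on the junction, and $g\varphi$ on the return. These expressions also agree on overlaps.

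Finally, stretch the zero section of the layer over its union with the two zeroth laps. Extend this to a neighbourhood by the Lagrangian neighbourhood theorem, relative to the ends. The primitive along a zeroth lap ends with the value $a\rho_0=a\psi|_Y$, so exactness is preserved.

Inside the loops, the image of the layer has fibre near $Y$, while all the other images have fibre in $\iota(F)$. So we obtain an embedding $\iota'$ near the core.

*The Lagrangian.* Extend $M$ through the upper legs, the junctions and the layer by the product of $Y$ with an arc. Push this arc slightly to the side on which the upper legs branch off. It then misses the zeroth laps and the zero section of the layer. Hence the resulting copy of $M'$ misses the image of the core.

On the upper legs, that image has fibre in $\iota(F)$, so the arc may be changed freely there. Adjusting its area, for each component of $Y$, makes $M'$ exact.

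*The trivialization.* The homotopy $\iota^*\mathfrak t\simeq\mathfrak t$ stably trivializes the bundle induced by $TW$ on the mapping torus of $\iota$. The union of $W$ with the loops maps to this mapping torus, compatibly with stable tangent bundles. There $\iota'$ becomes homotopic to the identity, by sliding once around. This gives a trivialization which is invariant up to homotopy. It extends across the layer because the gluing preserves the framings. ∎

### 4.2 Odd-dimensional spheres

**Proposition 4.2.1.** *There is an integer $e$ such that $S^a\times D^e$, with its standard framing, is wandering for every odd $a\ge3$.*

*Proof.* We first construct joins. Let $X_1,X_2$ be wandering. After multiplying by discs and rounding corners, each $X_i$ embeds with its framing as a domain in the boundary of a ball $\mathbb B_i$. Regard $X_i$ as a face of $\mathbb B_i$. By Proposition 4.1.1,
$$(X_1\times\mathbb B_2)\cup_{X_1\times X_2}(\mathbb B_1\times X_2)$$
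is wandering. It is a framed domain in a sphere, homotopy equivalent to the join $X_1*X_2$.

Apply this to $C$ and $C\sqcup C\sqcup C$. The result $J$ is homotopy equivalent to a wedge of three copies of $\Sigma(C\wedge C)$ and two copies of $\Sigma C$. This is a simply connected wedge of spheres, and none of its reduced Betti numbers equals one.

The companion matrices $A$ of $x^2-x+1$ and $x^3-x+1$ have both $A$ and $A-1$ invertible over $\mathbb Z$. Their direct sums give a self-equivalence $h$ of $J$ such that $h_*-1$ is invertible on reduced homology.

After multiplying $J$ by a large disc, $h$ is realized by a diffeomorphism which preserves the framing up to homotopy. Indeed, Smale–Hirsch theory and general position give a framed embedding $J\to\operatorname{int}J$ in this class, and its complement is an $h$-cobordism.

By Proposition 4.1.1, the mapping torus $T$ of this diffeomorphism is wandering. As in [CS76], the Wang sequence shows that $T$ has the homology of a circle. Thus $T*T\simeq S^3$ and $T*T*T\simeq S^5$. After multiplying by discs, the $h$-cobordism theorem identifies the corresponding domains with unknotted tubular neighbourhoods of $S^3$ and $S^5$. This proves the cases $a=3,5$, with a common $e$.

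The remaining cases follow by induction, with the same $e$, from
$$S^{a+4}\times D^e=\big((S^3\times D^e)\times D^{a+1}\big)\cup\big(D^4\times(S^a\times D^e)\big).\qquad∎$$

### 4.3 Discs with disjoint boundaries

**Proposition 4.3.1.** *For every sufficiently large odd $n$ there is a Weinstein domain $W^{2n}$ with pairwise disjoint Lagrangian spheres $L_1,L_2,\ldots$ such that:*

1. *The $L_k$ have Legendrian lifts in a fixed compact subset of $\widehat W\times\mathbb R$.*
2. *There is a contact embedding of $\widehat W\times\mathbb R$ into the boundary of a subcritical Weinstein domain with trivial complex tangent bundle, under which each lift bounds an embedded Lagrangian disc.*

*Proof.* Write $n=a+b+1$ with $a,b$ odd and larger than $e+1$. Regard $D^{n+1}$ as a manifold with the three faces
$$X_1=S^a\times D^{b+1},\qquad S^a\times S^b\times[0,1],\qquad X_2=D^{a+1}\times S^b.$$
By Proposition 4.2.1, each $X_i$ is wandering, with data $(W_i,\iota_i)$. Each $W_i$ has the cotangent bundle of a disc as a factor, so $W_i^c$ is subcritical.

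Form the loops $\mathcal L(W_i)$, with fibre the whole of $W_i$, and attach their entries to the faces $X_i$ of $T^*D^{n+1}$. After rounding corners, we obtain a block $\mathcal X$ with a single face $W$.

Cut as in the proof of Proposition 4.1.1. By Lemma 2.2.1, $W$ is Weinstein, and the handles of $\mathcal X^c$ have index at most one more than those of the $W_i^c$. So $\mathcal X^c$ is subcritical. The trivializations of the loops agree with that of $T^*D^{n+1}$ on the entries. Hence $T\mathcal X$ is stably trivial, and therefore trivial for dimension reasons.

Extend the zero section $D^{n+1}$ through $k$ laps in each loop, and then out through the upper leg with fibre $\iota_i^k(X_i)$. This gives an embedded Lagrangian disc $D_k$.

The face $W$ consists of $W_1$ and $W_2$, the loops of their boundaries, and a layer over $Y=S^a\times S^b$. In each direction from the layer, $\partial D_k$ runs through $k$ laps and is capped off by $\iota_i^k(X_i)$. As before, we choose the switches so that the upper legs branch off to the same side. Push the arc of $\partial D_k$ to that side by $\epsilon_k$, letting the displacement die out on the upper legs. Here $\epsilon_k>0$ is small and strictly decreasing, with $k\epsilon_k$ bounded. Call the result $L_k$.

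Let $k<l$. In the loops, $L_k$ and $L_l$ can only meet where they have the same fibre $Y_j$. In the layer, and for $j<k$, their arcs are distinct and parallel. For $j=k$, the arc of $L_k$ lies on the side of the upper leg and leaves through it. Their caps are disjoint as well. So the $L_k$ are pairwise disjoint. They lie in a compact set and have uniformly bounded primitives, which proves (1).

The end of $\mathcal X^c$ at the face is the positive half of the symplectization of $\widehat W\times\mathbb R$. Extend $D_k$ over it by the Lagrangian suspension of the isotopy from $\partial D_k$ to $L_k$, followed by the Liouville flow of $W$. The extended disc is embedded and ends in the cylinder over a lift of $L_k$. Any two lifts are Legendrian isotopic, so (2) follows. ∎

## 5 Proof of Theorem B – Part 3

### 5.1 A core with one singular point

Let $K$ be the core of the Weinstein domain $W$ in Proposition 4.3.1. The backward flow of the contact field $Z+z\partial_z$ carries any compact subset of $\widehat W\times\mathbb R$ into any neighbourhood of $K=K\times0$. It keeps the projections of the Legendrians embedded and disjoint. Bounding a Lagrangian disc is invariant under Legendrian isotopy. So only the germ of the contact embedding along $K$ matters.

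**Lemma 5.1.1.** *We may assume that the embedding is a map $j$ from a neighbourhood of $K$ to $S^{2n+1}$, that the discs lie in the ball, and that:*

1. *$j^*\alpha=dz+\lambda$.*
2. *$j(K)$ is a smooth Legendrian away from one point $o$. Near $o$ it is a cone of great circle arcs over a closed Legendrian submanifold of the unit sphere in $o^\perp$.*
3. *The Hopf projection of $j(K)$ is injective apart from finitely many transverse double points, none of which involves $o$.*

*Proof.* By (F1), we can attach handles to the subcritical domain to obtain the standard ball, up to homotopy. By general position, their attaching spheres miss the image of $K$. The discs extend by Liouville cylinders. This gives a germ $j$ with values in $S^{2n+1}$. Its image misses a point, so it induces a trivialization of $TW$.

Write $W$ as a subcritical domain $W_0$ with $n$-handles attached. Apply (F1) to $W_0$ with this trivialization. Generically the new attaching spheres miss those of the $n$-handles, so both sets of handles can be attached, as in [Laz20]. The result $W'$ contains $W$, and $j$ extends near its core by (F2).

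After a Weinstein homotopy, $W'$ is the standard ball with $n$-handles attached. Replace $W$ by this domain. Its core is smooth away from the centre of the ball, where it is a cone.

After a contact isotopy of the sphere, $j$ agrees near the centre with the strict Darboux chart
$$(w,z)\mapsto e^{iz}\big(\sqrt{1-|w|^2}\,o+w\big),\qquad w\in o^\perp.$$
This gives (2). A generic contact isotopy supported away from $o$ gives (3).

For (1), let $\alpha_t=h_t(dz+\lambda)$ interpolate linearly between $dz+\lambda$ and $j^*\alpha$. Let $R_t$ be its Reeb field. Choose hypersurfaces which contain $K$, are transverse to $R_t$, and equal $\{z=0\}$ near the centre. Solve $R_tH_t=-\dot h_t/h_t$ with $H_t=0$ on these hypersurfaces. The contact flow of $H_t$ preserves $K$, is the identity near the centre, and pulls $\alpha_t$ back to $\alpha_0$. Precompose $j$ with its time-one map. ∎

Now $j$ is a strict embedding of $U\times(-3\theta_0,3\theta_0)$, for some neighbourhood $U$ of $K$ and some $\theta_0>0$.

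### 5.2 The polynomial

Each double point comes from a pair $q,\ q'=e^{i\theta}q$ in $j(K)$. Precompose $j$ with the strict lift of a Hamiltonian flow on $U$ whose Hamiltonian has size $O(1/d)$, is supported near the points $q$, and is constant close to each of them. In this way we arrange that $e^{id\theta}=1$ for every pair.

Call the new image $K_d$. For large $d$ it has the same double points. It is unchanged near $o$ and converges smoothly to $j(K)$ elsewhere. Let $\Sigma\subset K_d$ consist of $o$ and all the points $q,q'$. Put
$$f(z)=I(z)+M\sum_{q\in\Sigma}\langle z,q\rangle^d,\qquad I(z)=d^{n/2}\int_{K_d}\langle z,w\rangle^d\,dw,$$
where $dw$ is Riemannian volume. This is a homogeneous polynomial of degree $d$.

**Lemma 5.2.1.** *For a suitable $M>0$ and all large $d$, we have $\operatorname{Re}f>0$ on $K_d$.*

*Proof.* Write $\operatorname{dist}$ for the distance between projections to $\mathbb CP^n$, so that $|\langle z,w\rangle|=\cos\operatorname{dist}(z,w)$. The part of $K_d$ over a ball of radius $\rho$ has volume $O(\rho^n)$. Hence $|I|\le C_0$ on the sphere, with $C_0$ independent of $d$. Also, the contribution from $\operatorname{dist}(z,w)\ge R/\sqrt d$ tends to zero uniformly as $R\to\infty$.

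Along a unit speed Legendrian curve $w(s)$ with $w(0)=z$ we have
$$\operatorname{Im}\langle z,w'(s)\rangle=\operatorname{Im}\langle z-w(s),w'(s)\rangle.$$
So if the curve has curvature at most $\varkappa$, then
$$\operatorname{Im}\langle z,w(s)\rangle=O(\varkappa s^3).\tag{5.2.1}$$

Suppose $z_d\in K_d$ and $\sqrt d\operatorname{dist}(z_d,\Sigma)\to\infty$. The curvature of $K_d$ near $z_d$ is then $o(\sqrt d)$. After rescaling by $\sqrt d$, the projection of $K_d$ converges to a single Lagrangian plane. By (5.2.1),
$$I(z_d)\longrightarrow\int_{\mathbb R^n}e^{-|x|^2/2}dx=(2\pi)^{n/2}.$$
Hence there is $R$ such that, for large $d$, we have $\operatorname{Re}I>1$ at all points of $K_d$ with $\operatorname{dist}(z,\Sigma)\ge R/\sqrt d$.

Next let $q\in\Sigma$, and let $z\in K_d$ satisfy $\operatorname{dist}(z,q)=O(1/\sqrt d)$. Then the argument of $\langle z,q\rangle^d$ tends to zero. For $q=o$ it is exactly zero, by the cone condition. For the other points this follows from (5.2.1) and $\langle z,q\rangle^d=\langle z,q'\rangle^d$. Farther from $q$, the modulus tends to zero.

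So each term of the sum has real part at least $-o(1)$, uniformly on $K_d$. Within distance $R/\sqrt d$ of $\Sigma$, the sum has real part at least $e^{-R^2/2}-o(1)$. Take $M>(C_0+1)e^{R^2/2}$. ∎

*Proof of Theorem B.* Perturb $f$ so that it has an isolated critical point and still satisfies Lemma 5.2.1. Contract the lifts of the $L_k$ into a neighbourhood of $K$ in $U\times(-\theta_0,\theta_0)$ on whose image $\operatorname{Re}f$ has a positive lower bound. Let $\Lambda_k$ be their images.

Properties (1) and (3) hold by construction. The embedding is strict, so the Reeb flow is translation in $z$. The projections to $U$ are embedded and pairwise disjoint, which gives (2). ∎

## 6 Proofs of Theorem A and the application

*Proof of Theorem A.* Apply Theorem B in two consecutive odd dimensions $n'$ and $n'+2$, with a common $\theta_0$. Choose $d_0>\pi/\theta_0$ large enough for both, and let $d\ge d_0$.

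For every sufficiently large odd $n$ we can write
$$n+1=\sum_{i=1}^N(n_i+1),\qquad n_i\in\{n',n'+2\}.$$
Let $f_i$ and $\Lambda_{i,k}$ be the data in the $i$-th factor $\mathbb C^{n_i+1}$, and put
$$F(z)=f_1(z_1)+\dots+f_N(z_N),\qquad X=\{[z:w]:w^d=F(z)\}\subset\mathbb CP^{n+1}.$$
The hypersurface $X$ is smooth, and $\pi[z:w]=[z]$ is a branched covering of $\mathbb CP^n$.

*The spheres.* Extend the disc bounding $\Lambda_{i,k}$ by its cone. Rescale the result to a Lagrangian $P_{i,k}\cong\mathbb R^{n_i+1}$ which is conical outside a ball of small radius $r_k$. Put
$$S_k=(P_{1,k}\times\dots\times P_{N,k})\cap S^{2n+1}.$$
At each point of $S_k$, some $|z_i|$ is at least $N^{-1/2}$. That coordinate lies in the conical part.

On each $P_{i,k}$ choose a vector field which is radial for an identification with $\mathbb R^{n_i+1}$ and equals the Euler field on the cone. For small $r_k$, their sum is outward transverse to the unit sphere. So the intersection is transverse and $S_k$ is diffeomorphic to $S^n$. By symplectic reduction, $S_k\to\mathbb CP^n$ is a Lagrangian immersion.

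By Theorem B (3), we can also choose the $r_k$ so small that $\operatorname{Re}F\ge c>0$ on every $S_k$, with $c$ independent of $k$. Using the principal root, lift the immersion to
$$S_k\to X,\qquad z\mapsto[z:F(z)^{1/d}].$$

*Disjointness.* Suppose $z\in S_k$ and $z'\in S_l$ have the same image. Then $z'=e^{i\theta}z$ and $F(z')^{1/d}=e^{i\theta}F(z)^{1/d}$. Both roots have argument in $(-\pi/2d,\pi/2d)$, so we may take $|\theta|<\pi/d<\theta_0$. Apply Theorem B (2) to a coordinate with $|z_i|\ge N^{-1/2}$. It gives $\theta=0$ and $k=l$. So the lifts are embedded and pairwise disjoint.

*The symplectic form.* On all the lifts, $h=|w|^2/|z|^2$ is at least $c^{2/d}$. Let $\chi(h)$ equal $h$ near $0$ and be constant for $h\ge c^{2/d}/2$. For small $\epsilon>0$, the form
$$\pi^*\omega_{FS}+\epsilon\,i\partial\bar\partial\chi(h)$$
is Kähler, because its second term is positive on $\ker d\pi$ along $\{w=0\}$. It equals $\pi^*\omega_{FS}$ near the lifts, so they are Lagrangian.

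This form is cohomologous to the Fubini–Study form on $X$, so Moser's theorem identifies the two. All smooth hypersurfaces of the same degree and dimension are symplectomorphic, which completes the proof. ∎

*Proof of Theorem C.* The spheres above lie in a compact subset of $X\setminus\{w=0\}=\{F=1\}$. On this affine hypersurface, $\log|z|^2$ is an exhausting strictly plurisubharmonic potential for a multiple of $\pi^*\omega_{FS}$.

Its large sublevel sets are Stein domains. They are deformation equivalent to the Fermat Milnor fibre, because the homogeneous polynomials of degree $d$ with an isolated critical point form a connected family. So this Milnor fibre contains infinitely many pairwise disjoint Lagrangian spheres.

For $n\ge d$ it admits a $(d-1)$-dilation over $\mathbb Q$ by [Zho22, Theorem A]. Hence its capacity $c_1^{GH}$ is finite. ∎
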